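\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\saw}[1]{(\!(#1)\!)}
\newcommand{\BADFI}{\textup{\textsf{BadFI}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Kl}{Kl}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

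\title[Isogenies of prime degree and Hilbert reciprocity]{Strongly uniform bounds for isogenies of prime degree from Hilbert reciprocity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G05 (primary), 11G16, 11S31 (secondary)}

\begin{document}

\begin{abstract}
Banwait and Derickx showed that the prime degree of an isogeny of elliptic curves over a number field is bounded in terms of the degree of the field, provided that the signature of the isogeny satisfies a trace condition. Their theorem contains Merel's boundedness theorem for torsion primes. We give a simpler proof. Earlier arguments depend on a quotient of the modular Jacobian having rank zero. We use instead the product formula for the Hilbert symbol and a computation on the Tate curve.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Mazur \cite{Maz78}, an elliptic curve over $\Q$ has no rational isogeny of prime degree $p>163$. Over number fields of degree $d$ one expects, complex multiplication aside, a bound on $p$ in terms of $d$ alone. Banwait and Derickx \cite{BD} obtained such a bound under a condition on the \textbf{signature} $\eps\in\{0,4,6,8,12\}^d$ of the isogeny (see Section~\ref{sec:signatures}). The condition involves only the sum $\Tr\eps$ of the entries.

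Their result is phrased in terms of the following integers. For a prime power $Q$, let $S(Q)$ consist of $\pm1$, $\pm Q$ and the \textbf{Frobenius roots}, that is, the eigenvalues of Frobenius of the elliptic curves over $\F_Q$. Given a prime $q$, consider the finitely many integers
\begin{equation}\label{eq:norms}
\Nm_{\Q(\beta_1,\ldots,\beta_r)/\Q}\Big(q^{\Tr\eps}-\prod_{i=1}^r\beta_i^{12e_i}\Big),\qquad \sum_{i=1}^re_if_i=d,\quad \beta_i\in S(q^{f_i}),
\end{equation}
where $r$, $e_i$ and $f_i$ are positive integers. Let $B^\ast_{\eps,q}$ be the least common multiple of the nonzero ones. Put $B_{\eps,q}=0$ if one of them vanishes, and $B_{\eps,q}=B^\ast_{\eps,q}$ otherwise. For odd $q$, let $\BADFI(q,d)$ be the set of primes $p\neq q$ for which the map $D\mapsto[D-d\infty]$, from the symmetric power $X_0(p)^{(d)}$ to the winding quotient of $J_0(p)$, is not a formal immersion at the point $d\infty$ in characteristic $q$. Finally put $B^{\ast\ast}_{\eps,q}=B^\ast_{\eps,q}\prod\BADFI(q,d)$.

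\begin{theorem}[{Banwait--Derickx \cite[Theorem 1.2]{BD}}]\label{thm:main}
Suppose that an elliptic curve $E$ over a number field $k$ of degree $d$ has a $k$-rational isogeny of prime degree $p$ and signature $\eps$.
\begin{enumerate}[label=(\alph*)]
\item Let $\Tr\eps\not\equiv0\pmod 6$. Then $B_{\eps,q}$ is a nonzero multiple of $p$ for every prime $q$, and
\[p\leq(2^{\Tr\eps}+2^{12d})^{2^d}.\]
\item Let $\Tr\eps=0$ or $12d$. Then, for every odd prime $q\neq p$, the number $B^{\ast\ast}_{\eps,q}$ is a computable nonzero integer divisible by $p$, and
\[p\leq(3^{12d}+1)^{2^d}.\]
\item Let $\Tr\eps\equiv6\pmod{12}$, and let $q\geq5$ be prime. Then $B_{\eps,q}=0$, and $p$ divides $B^\ast_{\eps,q}$ or splits in $\Q(\sqrt{-q})$.
\end{enumerate}
\end{theorem}

The purpose of this paper is to give a simpler proof. A single congruence for the isogeny character accounts for everything except one case of part (b). That case contains Merel's theorem on torsion primes \cite{Mer96}, and it is where the difficulty lies. To describe it, let $C\subset E$ be a $k$-rational subgroup of order $p$. We say that $(E,C)$ \textbf{reduces to $\infty$} at a prime $v$ of $k$ if, over $\overline{k}_v$, the curve $E$ is a Tate curve and $C$ is its subgroup $\mu_p$.

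\begin{theorem}\label{thm:cusp}
Let $p\geq5$ and $q\neq2,p$ be primes, and let $[k:\Q]=d$. If $(E,C)$ reduces to $\infty$ at every prime of $k$ above $q$, then $p\leq65(qd)^6$ and $p\in\BADFI(q,d)$.
\end{theorem}

To prove this, we evaluate two rational functions on $E$ at a basis of $E[q^n]$ and apply Hilbert's product formula to the two values. The primes not above $q$ contribute nothing. Above $q$, the Steinberg relation shows that the symbol of $1-X$ and $1-Y$ obeys the same recursion as the product $\frac{X}{1-X}\cdot\frac{Y}{1-Y}$, and this evaluates the contribution as an explicit power series in the Tate parameter. For large $p$ the resulting equations force the Tate parameters to vanish, which is absurd.

\begin{remark}
The three numerical bounds and the divisibilities in (a) and (c) need only the basic theory of elliptic curves, the standard properties of the Hilbert symbol, and Weil's estimate for Kloosterman sums. Modular curves enter only because $\BADFI(q,d)$ is defined in terms of them. To translate that definition into a condition on power series we quote two results, stated in Section~\ref{sec:badfi}, neither of which concerns rational points. No Mordell--Weil group is used anywhere.
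\end{remark}

\subsection*{Connection with earlier work}

Isogeny characters were studied by Mazur \cite{Maz78}, Momose \cite{Mom95} and David \cite{Dav12}. The reduction of Theorem~\ref{thm:main} to the cuspidal case is due to Banwait and Derickx. We follow it in Section~\ref{sec:proof}, with a Newton polygon in place of their use of Waterhouse's theorem.

For the cuspidal case they rely on Parent \cite{Par99}, whose bound is somewhat sharper than that of Theorem~\ref{thm:cusp}; the difference does not affect Theorem~\ref{thm:main}. Like Merel, Parent needs the winding quotient to have rank zero. This is the theorem of Kolyvagin and Logachev \cite{KL90}, which rests on the Gross--Zagier formula, an Euler system, and the nonvanishing of twisted $L$-functions.

Yap \cite{Yap26} has recently proved Merel's theorem without \cite{KL90}, by an argument that he attributes to a language model. He applies Artin reciprocity to modular functions with CM divisors, and we take from his paper the idea of evaluating a global reciprocity law at points close to the cusp. His proof goes on to construct a rank zero quotient of $J_0(p)$, using $p$-adic modular forms, Coleman integration and Emerton's residue map, and then verifies the formal immersion criterion. He does not work out a bound, and to reach the whole winding quotient, which part (b) involves, he appeals to work based on Zhang's generalisation of the Gross--Zagier formula. Our reciprocity law is $q$-adic rather than $p$-adic. It therefore applies directly at the primes where $E$ is known to degenerate, and the Jacobian is not needed.

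The symbols we use are variants of the Beilinson--Kato elements. Their relation to products of weight one Eisenstein series is the subject of Kato's explicit reciprocity law \cite{Kat04}, proved with $p$-adic Hodge theory. Three-term relations among such symbols appear in \cite{Bru08,SV24}. Our contribution is the elementary evaluation on the Tate curve (Lemma~\ref{lem:key}) and its direct use to bound $p$. Of the remaining steps, Proposition~\ref{prop:relation} is Kamienny's argument \cite{Kam92} in logarithmic form (compare \cite{Bak99}). The use of Kloosterman sums in Proposition~\ref{prop:span} follows Merel, Fouvry, Oesterl\'e and Parent \cite{Mer96,Par99,DKSS23}, who work with modular symbols.

\subsection*{Layout of the paper}

Section~\ref{sec:background} collects the facts we need on signatures, Tate curves and Hilbert symbols. The reciprocity law is proved in Section~\ref{sec:reciprocity}. We deduce Theorem~\ref{thm:cusp} from it in Section~\ref{sec:cusp}, and Theorem~\ref{thm:main} in Section~\ref{sec:proof}.

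\section{Background}\label{sec:background}

A local field will mean a finite extension of some $\Q_\ell$. We write $\saw{x}=x-\lfloor x\rfloor-\frac12$ for $x\notin\Z$, and $\saw{x}=0$ for $x\in\Z$. This function is odd, and $\sum_{a\bmod M}\saw{x+a/M}=\saw{Mx}$.

\subsection{Isogeny characters and signatures}\label{sec:signatures}

Let $C$ be the kernel of the isogeny, and let $\lambda:\Gal(\overline k/k)\to\F_p^\times$ give the action on $C$. Let $\eps=(a_\sigma)$ be indexed by the embeddings of $k$ in its Galois closure. To say that the isogeny has \textbf{signature} $\eps$ means that
\[\prod_{\fq}\lambda(\Frob_\fq)^{12\ord_\fq(\alpha)}\equiv\prod_\sigma\sigma(\alpha)^{a_\sigma}\]
modulo a fixed prime above $p$, for all $\alpha\in k^\times$ prime to $p$. We use this only when $\alpha$ is a rational prime $q\neq p$. If $(q)=\prod_i\fq_i^{e_i}$, it reads
\begin{equation}\label{eq:signature}
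\prod_i\lambda(\Frob_{\fq_i})^{12e_i}=q^{\Tr\eps}\quad\text{in }\F_p.
\end{equation}

\subsection{Tate curves and the action of Frobenius}

We refer to \cite[Chapter V]{Sil94} and \cite[\S8.8]{KM85}. An elliptic curve over a local field $K$ either has potentially good reduction, or is the twist of a Tate curve $\overline K^\times/t^\Z$ by a character of order at most $2$. Here $t\in K$ and $0<|t|<1$, and the twist is trivial when the reduction is split multiplicative. We fix the sign of the Weil pairing $\zeta$ on $N$-torsion so that, on every Tate curve,
\begin{equation}\label{eq:weil}
\zeta(X,Y)=X^j/Y^i\qquad\text{when }X^N=t^i,\ Y^N=t^j.
\end{equation}
The function $\Theta(z)=\prod_{n\geq0}(1-t^nz)\prod_{n\geq1}(1-t^n/z)$ has simple zeros on $t^\Z$ and no others, and
\begin{equation}\label{eq:theta}
\Theta(tz)=\Theta(1/z)=-\Theta(z)/z.
\end{equation}

Fix a prime $\fP$ of $\overline\Q$ above $p$. The next lemma is classical; the argument in the potentially good case is from \cite{ST68}.

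\begin{lemma}\label{lem:frobenius}
Let $\fq\nmid p$ be a prime of $k$ of norm $Q$, and let $\Frob_\fq$ be any Frobenius element at $\fq$. Then $\lambda(\Frob_\fq)\equiv\beta\pmod\fP$ for some $\beta\in S(Q)$ satisfying one of the following:
\begin{enumerate}
\item $\beta$ is a Frobenius root, so that $|\beta|=\sqrt Q$;
\item $\beta=\pm Q$, and $(E,C)$ reduces to $\infty$ at $\fq$;
\item $\beta=\pm1$, and $(E/C,E[p]/C)$ reduces to $\infty$ at $\fq$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $E$ has good reduction over a finite Galois extension $L'$ of $k_\fq$. Let $L$ be the fixed field of $\Frob_\fq$ in $L'k_\fq^{\mathrm{nr}}$. The closed subgroup generated by $\Frob_\fq$ maps isomorphically onto $\Gal(k_\fq^{\mathrm{nr}}/k_\fq)=\widehat\Z$, so $L/k_\fq$ is finite and totally ramified, and $L'L/L$ is unramified. Hence $E$ has good reduction over $L$, and $\Frob_\fq$ acts on $E[p]$ as the Frobenius of an elliptic curve over $\F_Q$. This gives (1).

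Otherwise $E$ is a twisted Tate curve, and $\Frob_\fq$ acts by $\pm Q$ on $\mu_p\subset E[p]$ and by $\pm1$ on $E[p]/\mu_p$. If $C=\mu_p$ we obtain (2). If not, $C$ maps isomorphically onto $E[p]/\mu_p$ and is generated by a $p$th root $t'$ of $t$. Then $E/C$ is the Tate curve with parameter $t'$, and $E[p]/C=\mu_p$. This gives (3).
\end{proof}

\subsection{Hilbert symbols}

Let $N>1$ be a power of an odd prime $q$. The Hilbert symbol of a local field $L\supset\mu_N$ is $(a,b)_L=\rec_L(a)(b^{1/N})/b^{1/N}\in\mu_N$. We shall add such symbols over Galois orbits, with the following notation.

Let $K$ be a local field, $\Omega$ a finite $\Gal(\overline K/K)$-set, and $\zeta$ an equivariant map from $\Omega$ to the primitive $N$th roots of unity. Write $K(\omega)$ for the field of definition of $\omega\in\Omega$. For equivariant maps $a,b:\Omega\to\overline K^\times$, define $n(\omega)$ by $(a(\omega),b(\omega))_{K(\omega)}=\zeta(\omega)^{n(\omega)}$. It depends only on the orbit of $\omega$, and we put
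\[\langle a,b\rangle_\Omega=\sum_{\text{orbits}}n(\omega)\in\Z/N\Z.\]
The standard properties of the Hilbert symbol \cite[Chapters IV--VI]{Neu99} take the following form.
\begin{enumerate}[label=(H\arabic*)]
\item The pairing is bilinear and alternating, and $\langle a,1-a\rangle_\Omega=0$.
\item If $M\mid N$, its reduction modulo $N/M$ is the pairing formed with $\zeta^M$. If $\Omega'\to\Omega$ is an equivariant map, and $b$ and $\zeta$ are pulled back from $\Omega$, then $\langle a,b\rangle_{\Omega'}=\langle\prod a,b\rangle_\Omega$, with the product taken along the fibres.
\item If the residue characteristic is not $q$ and $a,b$ take unit values, then $\langle a,b\rangle_\Omega=0$. If it is $q$ and $a$ takes principal unit values, then
\[\langle a,\zeta\rangle_\Omega\equiv-\frac1N\Tr_{K/\Q_q}\sum_{\omega\in\Omega}\log a(\omega)\pmod N.\]
\item If $\Omega,\zeta,a,b$ are given over a number field $k$, then the pairings over the nonarchimedean completions $k_v$ sum to zero.
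\end{enumerate}
The formula in (H3) holds because, for a unit $a$, the automorphism $\rec_L(a)$ raises $q$-power roots of unity to the power $c=\Nm_{L/\Q_q}(a)^{-1}$; here $c\equiv1\pmod N$, so $c-1\equiv\log c\pmod{N^2}$. Property (H4) is the product formula in the fields $k(\omega)$, which have no real places.

\section{A reciprocity law for Tate parameters}\label{sec:reciprocity}

In this section and the next, $p\geq5$ and $q\neq2,p$ are primes. For $u\in\mu_p\setminus\{1\}$ and an integer $\kappa$ prime to $p$, define
\[
s(u;T)=\frac{1+u}{2(1-u)}+\sum_{i,m\geq1}(u^m-u^{-m})T^{im},\qquad
F_\kappa(T)=\frac1{2p}\sum_{u\in\mu_p\setminus\{1\}}s(u;T)\,s(u^\kappa;T).
\]
The coefficients $a_n$ of $F_\kappa$ lie in $\Z[1/2p]$. With $a_{n/q}=0$ for $q\nmid n$, put
\begin{equation}\label{eq:g}
g_\kappa(T)=\sum_{n\geq1}\big((q+1)a_n-a_{qn}-qa_{n/q}\big)T^n.
\end{equation}
Suppose that $E$ has Tate parameter $t_v$ at a prime $v\mid q$. For a series with bounded coefficients in $k_v$ and no constant term, we write
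\[I_v\Big(\sum_{n\geq1}b_nT^n\Big)=\Tr_{k_v/\Q_q}\sum_{n\geq1}\frac{b_n}{n}\,t_v^n .\]

\begin{theorem}\label{thm:reciprocity}
If $(E,C)$ reduces to $\infty$ at every prime of $k$ above $q$, then $\sum_{v\mid q}I_v(g_\kappa)=0$ for every $\kappa$ prime to $p$.
\end{theorem}

Replacing $k$ by a finite extension multiplies the sum by the degree of the extension. For the rest of this section we may therefore assume that $C\subset E(k)$, and that $E$ has good or split multiplicative reduction everywhere.

For nonzero $P\in C$, let $h_P$ be the function on $E$ with divisor $p(-P)-p(P)$ and $h_P(0)=1$. It satisfies $h_P(x)h_P(-x)=1$. On a Tate curve, let $P$ be represented by $u$, with $u^p=t^c$. Then \eqref{eq:theta} gives
\begin{equation}\label{eq:h}
h_P(z)=z^{2c-p}\big(\Theta(uz)/\Theta(u/z)\big)^p.
\end{equation}
When $u\in\mu_p$ this equals $-(\Theta(uz)/\Theta(z/u))^p$, that is,
\begin{equation}\label{eq:product}
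h_P(x)=-\prod_{\substack{X\mapsto x\\|X|\leq1}}\psi_u(X)^p\prod_{\substack{X\mapsto-x\\|X|<1}}\psi_u(X)^{-p},\qquad\psi_u(X)=\frac{1-uX}{1-u^{-1}X},
\end{equation}
where $X$ runs over lifts to the multiplicative group.

Let $N>1$ be a power of $q$ with $N\equiv1\pmod p$. Let $\cB$ be the set of ordered bases $(x,y)$ of $E[N]$, equipped with the Weil pairing $\zeta(x,y)$. For each prime $v$ of $k$, put
\[\Lambda_v=\sum_{P\in C\setminus\{0\}}\big\langle h_P(x),h_{\kappa P}(y)\big\rangle_\cB\in\Z/N\Z,\]
computed over $k_v$. By (H4) we have $\sum_v\Lambda_v=0$. We now evaluate each term.

\subsection{The primes not above \texorpdfstring{$q$}{q}}

\begin{lemma}\label{lem:away}
If $v\nmid q$, then $\Lambda_v=0$.
\end{lemma}

\begin{proof}
Let $x$ have order $N$. Suppose first that $E$ has good reduction. Since $h_P(x)h_P(-x)=1$ identically, $h_P$ has order zero along the special fibre. The reduction of $x$ has order $N$, so it differs from those of $\pm P$. Hence $h_P(x)$ is a unit, and (H3) applies. If $E$ is a Tate curve and $C=\mu_p$, then $h_P(x)$ is again a unit by \eqref{eq:product}, since a lift with $|X|=1$ is a primitive $N$th root of unity.

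There remains the case of a Tate curve with $C\neq\mu_p$. Put $\nu(z)=\ord(z)/\ord(t)$. This induces a Galois-invariant homomorphism $E(\overline k_v)\to\Q/\Z$, which is injective on $C$ and maps $E[N]$ onto $\frac1N\Z/\Z$. In particular $\nu(P\pm x)\neq0$.

We work in $L=k_v(E[N])$ modulo $N$th powers. The elements $-1$, $t$, $u$ and all principal units are $N$th powers, so each $x\in E[N]$ has a well-defined class. By \eqref{eq:theta} we have $\Theta(z)\equiv z^{-\lfloor\nu(z)\rfloor}$ when $\nu(z)\notin\Z$. Thus \eqref{eq:h} gives
\[h_P(x)\equiv x^{A_P(\nu(x))},\qquad A_P(\xi)=p\saw{\nu(P)+\xi}+p\saw{\nu(P)-\xi}\in\Z.\]
The Hilbert symbol $(x,y)_L$ is an alternating pairing on $E[N]$, hence a fixed power of $\zeta(x,y)$. As $(x,y)$ runs over $\cB$, the pair $(\nu(x),\nu(y))$ takes each value of order $N$ in $(\Q/\Z)^2$ equally often, and every orbit in $\cB$ has size $[L:k_v]$. So $\Lambda_v$ is an integer multiple of $\Sigma_N-\Sigma_{N/q}$, where
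\[\Sigma_M=\sum_{P\neq0}\ \sum_{\xi,\xi'\in\frac1M\Z/\Z}A_P(\xi)A_{\kappa P}(\xi')=4p^2\sum_{P\neq0}\saw{\nu(MP)}\saw{\nu(\kappa MP)}.\]
Multiplication by a power of $q$ permutes $C\setminus\{0\}$, so $\Sigma_N=\Sigma_{N/q}$.
\end{proof}

\subsection{The primes above \texorpdfstring{$q$}{q}}

Fix $v\mid q$ and write $t=t_v$, so that $C=\mu_p\subset k_v$. For $i,j\geq0$, let $\Omega_{ij}$ be the set of pairs $(X,Y)$ such that $X^N=t^i$, $Y^N=t^j$, and $\zeta=X^j/Y^i$ is a primitive $N$th root of unity. By \eqref{eq:weil}, these sets together consist of the lifts of the bases of $E[N]$ with $|X|,|Y|\leq1$. Note that $\Omega_{00}$ is empty. Put
\[\rho(X)=\frac X{1-X},\qquad\delta_u(X)=\rho(uX)-\rho(u^{-1}X).\]
Inside $I_v$ we read $X$ and $Y$ as $N$th roots of $T^i$ and $T^j$. The sums over $\Omega_{ij}$ that occur there are then, by symmetry, power series in $T$ with integral coefficients in $k_v$, of order at least $(i+j)/N$. Congruences modulo $N$ are taken in $\Q_q/N\Z_q$.

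\begin{lemma}\label{lem:key}
For $u,w\in\mu_p\setminus\{1\}$ and $i,j\geq0$, we have
\[\big\langle\psi_u(X),\psi_w(Y)\big\rangle_{\Omega_{ij}}\equiv\frac1{N^2}\,I_v\Big(\sum_{\Omega_{ij}}\delta_u(X)\delta_w(Y)\Big)\pmod N.\]
\end{lemma}

\begin{proof}
We may assume that $n=i+j>0$. For $u,w\in\mu_p$, with $u\neq1$ if $i=0$ and $w\neq1$ if $j=0$, define
\[\Delta_{i,j}(u,w)=\langle1-uX,1-wY\rangle_{\Omega_{ij}}-\frac1{N^2}\,I_v\Big(\sum_{\Omega_{ij}}\rho(uX)\rho(wY)\Big)\in\Q_q/N\Z_q.\]
We claim that
\begin{equation}\label{eq:recursion}
\Delta_{i,j}(u,w)=\Delta_{i,i+j}(u,uw)+\Delta_{i+j,j}(uw,w).
\end{equation}

Let us first see that this suffices. If $i,j>0$ and $i+j$ is large, both terms of $\Delta_{i,j}$ vanish: the first because one of its entries is an $N$th power, and the second because the series has high order. By descending induction on $i+j$, it follows that $\Delta_{i,j}=0$ for all $i,j>0$. For $i=0$, equation \eqref{eq:recursion} now reads $\Delta_{0,j}(u,w)=\Delta_{0,j}(u,uw)$. Since $u$ generates $\mu_p$, the value $\Delta_{0,j}(u,w)$ is independent of $w$. Likewise $\Delta_{i,0}(u,w)$ is independent of $u$. In every case
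\[\Delta_{i,j}(u,w)-\Delta_{i,j}(u^{-1},w)-\Delta_{i,j}(u,w^{-1})+\Delta_{i,j}(u^{-1},w^{-1})=0,\]
which is the lemma.

To prove \eqref{eq:recursion}, we compare the identities
\begin{align*}
\langle1-a,1-b\rangle&=\langle1-a,1-ab\rangle+\langle1-ab,1-b\rangle+\langle1-ab,a\rangle,\\
\rho(a)\rho(b)&=\rho(a)\rho(ab)+\rho(ab)\rho(b)+\rho(ab).
\end{align*}
The first is (H1) applied to $\frac{1-a}{1-ab}+\frac{a(1-b)}{1-ab}=1$, and the second is immediate. Take $a=uX$ and $b=wY$, and put $Z=XY$. The maps sending $(X,Y)$ to $(X,Z)$ and to $(Z,Y)$ are equivariant bijections from $\Omega_{ij}$ onto $\Omega_{i,i+j}$ and $\Omega_{i+j,j}$, and they preserve $\zeta$. The elements of $\mu_p$ are $N$th powers. So it remains to show that the two last terms,
\[
U=\langle1-uwZ,X\rangle_{\Omega_{ij}}
\]
and
\[
\widetilde U=\frac1{N^2}\,I_v\Big(\sum_{\Omega_{ij}}\rho(uwZ)\Big)=-\frac1{nN}\Tr_{k_v/\Q_q}\sum_{\Omega_{ij}}\log(1-uwZ),
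\]
agree modulo $N$. We have $X^n=\zeta Z^i$, and $\langle1-uwZ,Z\rangle=0$ by (H1). Hence (H3) gives
\begin{equation}\label{eq:timesn}
nU=\langle1-uwZ,\zeta\rangle_{\Omega_{ij}}\equiv n\widetilde U\pmod N.
\end{equation}

To remove the factor $n$, choose a power $M$ of $q$ with $M\equiv1\pmod p$ and $M/n\in\Z_q$. Form $\Omega_{ij}'$, $U'$ and $\widetilde U'$ with $MN$ in place of $N$. Then \eqref{eq:timesn} for $MN$ gives $U'\equiv\widetilde U'\pmod N$. In the coordinates $(X,Z)$, the fibre of the $M$th power map $\Omega'_{ij}\to\Omega_{ij}$ over $(X_0,Z_0)$ consists of all pairs of $M$th roots of $X_0$ and $Z_0$, and
\[\prod_{Z^M=Z_0}(1-uwZ)=1-uwZ_0,\qquad\prod_{X^M=X_0}X=X_0.\]
The first product shows that $\widetilde U'=\widetilde U$. Applying (H2) once in each variable shows that $U'\equiv U\pmod N$. Thus $U\equiv\widetilde U\pmod N$.
\end{proof}

\begin{lemma}\label{lem:above}
If $v\mid q$, then $\Lambda_v\equiv\dfrac{8p^3}{q}\,I_v(g_\kappa)\pmod N$.
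\end{lemma}

\begin{proof}
Expand $\Lambda_v$ bilinearly using \eqref{eq:product}; the tails of the products are $N$th powers. Replacing $x$ by $-x$ inverts $\zeta(x,y)$, and this cancels the sign of the exponent $-p$. The same holds for $y$. So a lift $X$ with $X^N=t^i$ is counted with weight $m(X)$, where $m(X)=1$ if $i=0$ and $m(X)=2$ if $i>0$. Lemma~\ref{lem:key} then gives $\Lambda_v\equiv p^2N^{-2}I_v(W)$, where
\[W=\sum_{u\in\mu_p\setminus\{1\}}\ \sum_{(X,Y)}m(X)\delta_u(X)\,m(Y)\delta_{u^\kappa}(Y).\]
Here $X$ and $Y$ run over the $N$th roots of nonnegative powers of $T$ whose images generate $E[N]$.

For a subgroup $D\subseteq E[N]$, let $W_D$ be the same sum taken over all pairs with images in $D$. Inclusion and exclusion in $E[N]/qE[N]$ gives
\[W=W_{E[N]}+qW_{E[N/q]}-\sum_{[E[N]:D]=q}W_D.\]
The preimage of $D$ in $\mu_N\times T^{\frac1N\Z}$ has the form $\mu_M\times Z^\Z$, with $Z$ of positive order in $T$. From $\sum_{\xi\in\mu_M}\rho(\xi z)=M\rho(z^M)$ we obtain
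\[\sum_{X\text{ over }D}m(X)\delta_u(X)=2M\,s(u^M;Z^M),\qquad\text{and hence}\qquad W_D=8pM^2F_\kappa(Z^M).\]
The pair $(M,Z^M)$ equals $(N,T)$ for $D=E[N]$, and $(N/q,T)$ for $D=E[N/q]$. For the $q+1$ subgroups of index $q$ it equals $(N,T^q)$ once, and $(N/q,T')$ once for each $q$th root $T'$ of $T$. Therefore
\[W=\frac{8pN^2}{q}\Big((q+1)F_\kappa(T)-qF_\kappa(T^q)-\frac1q\sum_{T'^q=T}F_\kappa(T')\Big)=\frac{8pN^2}q\,g_\kappa.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reciprocity}]
By (H4) and Lemmas~\ref{lem:away} and~\ref{lem:above}, the number $\frac{8p^3}q\sum_{v\mid q}I_v(g_\kappa)$ lies in $N\Z_q$. It does not depend on $N$, and $N$ can be taken arbitrarily large.
\end{proof}

\section{Bounds in the case of cuspidal reduction}\label{sec:cusp}

Consider the $\Q$-linear combinations $\sum b_nT^n$ of the series $g_\kappa$ that have $q$-integral coefficients. Let $V_d\subseteq\F_q^d$ be the space formed by their vectors $(b_1,\ldots,b_d)$ modulo $q$. Theorem~\ref{thm:cusp} follows at once from the three propositions of this section.

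\begin{proposition}\label{prop:relation}
If $[k:\Q]=d$ and $(E,C)$ reduces to $\infty$ at every prime of $k$ above $q$, then $V_d\neq\F_q^d$.
\end{proposition}

\begin{proof}
Let $t_1,\ldots,t_d$ be the images of the $t_v$ under the $\Q_q$-embeddings $k_v\to\overline\Q_q$, for all $v\mid q$. Write $\prod_j(1-t_jT)=1+\sum_{n\geq1}c_nT^n$. The $c_n$ lie in $q\Z_q$ and vanish for $n>d$, and $c_d\neq0$. Let $q^e$ be the largest power of $q$ dividing all of them. Since $q$ is odd and $e\geq1$, taking logarithms gives
\[-\frac1n\sum_jt_j^n\equiv c_n\pmod{q^{e+1}}\qquad\text{for all }n\geq1.\]
By Theorem~\ref{thm:reciprocity}, every vector of $V_d$ therefore satisfies the nontrivial equation $\sum_{n\leq d}(c_n/q^e)\,b_n=0$ in $\F_q$.
\end{proof}

\subsection{Large primes}

\begin{proposition}\label{prop:span}
If $p>65(qd)^6$, then $V_d=\F_q^d$.
\end{proposition}

\begin{proof}
It suffices to find, for each $1\leq l\leq d$, some $\kappa$ with $g_\kappa=T^l+O(T^{l+1})$. Put $R=ql$. We first find integers $\kappa,\kappa'$ such that
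\begin{equation}\label{eq:box}
\kappa\kappa'\equiv1\pmod p,\qquad\frac pR<\kappa<\frac pR+\frac p{R^2}+1,\qquad-\frac pR<\kappa'<0.
\end{equation}
Let $\mathcal X$ and $\mathcal Y$ be the sets of integers in $[0,p/2R^2)$ and $[0,p/2R)$, of sizes $A\geq p/2R^2$ and $B\geq p/2R$. Take $\kappa=\lceil p/R\rceil+x_1+x_2$ and $\kappa'=-y_1-y_2$, with $x_i\in\mathcal X$ and $y_i\in\mathcal Y$. Writing $\mathrm e(x)=\exp(2\pi\sqrt{-1}\,x/p)$, the number of choices with $\kappa\kappa'\equiv1$ is
\[\frac1{p^2}\sum_{m,n\bmod p}\Kl(m,n)\sum_{x_1,x_2,y_1,y_2}\mathrm e(-m\kappa-n\kappa'),\qquad\Kl(m,n)=\sum_{z\in\F_p^\times}\mathrm e(mz+nz^{-1}).\]
The term $m=n=0$ contributes $(p-1)A^2B^2/p^2$. In the other terms $|\Kl(m,n)|\leq2\sqrt p$ by \cite{Wei48}, and by Parseval's identity the absolute values of all the inner sums add up to $p^2AB$. So the number of choices is at least $AB\big((p-1)/4R^3-2\sqrt p\big)$. This is positive because $p>65R^6$, and \eqref{eq:box} follows.

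The constant term of $s(u;T)$ equals $\sum_{c\bmod p}\saw{c/p}u^{-c}$. Written in this way, $s(u;T)$ vanishes at $u=1$, so the sum defining $F_\kappa$ may be taken over all of $\mu_p$. For $n\geq1$, orthogonality gives
\[a_n=\sum_{m\mid n}\Big(\saw{\kappa m/p}+\saw{\kappa'm/p}\Big)+\sum_{\substack{im+jm'=n\\i,j,m,m'\geq1}}\Big([m\equiv-\kappa m']-[m\equiv\kappa m']\Big).\]
Here the congruences are modulo $p$, and a square bracket is $1$ if its condition holds and $0$ otherwise.

Let $n\leq R$. In the second sum $m,m'<R$, and \eqref{eq:box} gives $R\leq\kappa m'\leq p-R$. So that sum vanishes. For $1\leq m\leq R$, the same inequalities give $\lfloor\kappa m/p\rfloor=[m=R]$ and $\lfloor\kappa'm/p\rfloor=-1$. Hence, with $\sigma_1(n)$ the sum of the divisors of $n$,
\[a_n=\frac{\kappa+\kappa'}p\,\sigma_1(n)-[n=R]\qquad(1\leq n\leq R).\]
Since $\sigma_1(qn)+q\sigma_1(n/q)=(q+1)\sigma_1(n)$, definition \eqref{eq:g} gives $g_\kappa=T^l+O(T^{l+1})$.
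\end{proof}

\subsection{Comparison with formal immersions}\label{sec:badfi}

It remains to express the definition of $\BADFI(q,d)$ in terms of $V_d$. Let $\mathcal W\subseteq S_2(\Gamma_0(p))$ be the space of cusp forms annihilated by the winding ideal. It is the span of the newforms $f$ with $L(f,1)\neq0$. We identify modular forms with their expansions in $T$ at $\infty$, and quote two results.
\begin{enumerate}[label=(\Roman*)]
\item (Kamienny \cite{Kam92}; see \cite[Theorem 5]{Reb09}.) The prime $p$ lies outside $\BADFI(q,d)$ if and only if the vectors $(b_1,\ldots,b_d)$ modulo $q$, for $\sum b_nT^n\in\mathcal W$ with coefficients in $\Z_{(q)}$, span $\F_q^d$.
\item (Borisov--Gunnells \cite[main theorem]{BG01}.) The $s(u;T)$ are weight one forms on $\Gamma_1(p)$, which the diamond operators permute by $u\mapsto u^a$. Modulo Eisenstein series, the products $s(u;T)s(w;T)$ span the same space as the weight two newforms $f$ on $\Gamma_1(p)$ with $L(f,1)\neq0$.
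\end{enumerate}
The first is a computation of cotangent spaces, and the second a computation with Manin symbols.

\begin{proposition}\label{prop:badfi}
We have $p\in\BADFI(q,d)$ if and only if $V_d\neq\F_q^d$. In particular, the set $\BADFI(q,d)$ is finite and computable.
\end{proposition}

\begin{proof}
Averaging (II) over the diamond operators shows that the $F_\kappa$ span $\mathcal W$ modulo the Eisenstein series on $\Gamma_0(p)$. The operator that takes $F_\kappa$ to $g_\kappa$ is $q+1$ minus the $q$th Hecke operator. It kills that Eisenstein series, and multiplies a newform $f$ by $q+1-a_q(f)\neq0$. So the $g_\kappa$ span $\mathcal W$. As they have rational coefficients, their $\Q$-span is $\mathcal W\cap\Q[[T]]$, and the equivalence follows from (I).

By Proposition~\ref{prop:span}, no element of $\BADFI(q,d)$ exceeds $65(qd)^6$. For each prime up to this bound, (I) is a finite computation with cusp forms.
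\end{proof}

\section{Strongly uniform bounds and the proof of the main theorem}\label{sec:proof}

Let $E$, $p$ and $\eps$ be as in Theorem~\ref{thm:main}, and write $\tau=\Tr\eps$. Taking all $\beta_i=1$, or all $\beta_i=q^{f_i}$, shows that
\begin{equation}\label{eq:trivial}
q^\tau-1\qquad\text{and}\qquad q^\tau-q^{12d}
\end{equation}
are among the integers \eqref{eq:norms}. In parts (a) and (c) we have $0<\tau<12d$, so both are nonzero and divide $B^\ast_{\eps,q}$. In those parts, then, $p\mid B^\ast_{\eps,q}$ if $p=q$ or $p=2$.

Now let $q\neq p$, and write $(q)=\prod_{i=1}^r\fq_i^{e_i}$ with $\fq_i$ of norm $q^{f_i}$. Choose $\beta_i\in S(q^{f_i})$ by Lemma~\ref{lem:frobenius}. By \eqref{eq:signature}, the algebraic integer
\[\gamma=q^\tau-\prod_{i=1}^r\beta_i^{12e_i}\]
lies in $\fP$, so $p$ divides its norm. The field $\Q(\beta_1,\ldots,\beta_r)$ has degree at most $2^d$, and every conjugate of $\beta_i$ has absolute value at most $q^{f_i}$. Hence
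\begin{equation}\label{eq:nonzero}
\gamma\neq0\quad\Longrightarrow\quad p\mid B^\ast_{\eps,q}\ \text{ and }\ p\leq(q^\tau+q^{12d})^{2^d}.
\end{equation}

\begin{proof}[Proof of part (b)]
By Proposition~\ref{prop:badfi}, $B^{\ast\ast}_{\eps,q}$ is a computable nonzero integer. By \eqref{eq:trivial} it is divisible by $q^{12d}-1$, which settles the case $p\leq3$. Let $p\geq5$.

Suppose that $\gamma\neq0$. Then $p\mid B^\ast_{\eps,q}$ and $p\leq(q^{12d}+1)^{2^d}$. For $\tau=0$ both statements are \eqref{eq:nonzero}. For $\tau=12d$ the divisibility is again \eqref{eq:nonzero}, and for the bound we estimate instead the norm of $1-\prod_i(q^{f_i}/\beta_i)^{12e_i}$. This is also a nonzero element of $\fP$, and $q^{f_i}/\beta_i\in S(q^{f_i})$.

Suppose that $\gamma=0$. Comparing absolute values, we find that $|\beta_i|=1$ for all $i$ if $\tau=0$, and $|\beta_i|=q^{f_i}$ for all $i$ if $\tau=12d$. By Lemma~\ref{lem:frobenius}, one of the pairs $(E/C,E[p]/C)$ and $(E,C)$ reduces to $\infty$ at every prime above $q$. Theorem~\ref{thm:cusp} gives $p\in\BADFI(q,d)$ and $p\leq65(qd)^6$.

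In both cases $p\mid B^{\ast\ast}_{\eps,q}$. The stated bound follows on taking $q=3$, since $65(3d)^6<3^{12d}$.
\end{proof}

\begin{proof}[Proof of part (a)]
For every $\beta\in S(q^f)$, the number $|\beta|^{12}$ is a power of $q^6$. As $6\nmid\tau$, none of the integers \eqref{eq:norms} vanishes. Thus $B_{\eps,q}=B^\ast_{\eps,q}\neq0$, and $p$ divides it by \eqref{eq:trivial} if $q=p$ and by \eqref{eq:nonzero} otherwise. The bound is trivial for $p=2$, and for odd $p$ it is \eqref{eq:nonzero} with $q=2$.
\end{proof}

\begin{proof}[Proof of part (c)]
Write $\tau=12n+6$, so that $n<d$. By Deuring's theorem \cite{Deu41} there is an elliptic curve over $\F_q$ with trace of Frobenius zero, so $\sqrt{-q}\in S(q)$. In \eqref{eq:norms} take $r=d$ and $e_i=f_i=1$, with $n$ entries equal to $q$, one equal to $\sqrt{-q}$, and the others equal to $1$. This norm vanishes, so $B_{\eps,q}=0$.

Now suppose that $p\nmid B^\ast_{\eps,q}$. Then $p\neq2,q$, and $\gamma=0$ by \eqref{eq:nonzero}. Let $\ord$ be a valuation of $\overline\Q$ with $\ord(q)=1$. We have $\sum_ie_i\ord(\beta_i)=n+\frac12$, so some $\ord(\beta_i)$ is not an integer. This $\beta_i$ is a Frobenius root, so it satisfies $\beta_i^2-a\beta_i+q^{f_i}=0$ with $a\in\Z$ and $a^2\leq4q^{f_i}$. The Newton polygon has a nonintegral slope, so $f_i$ is odd and $\ord(a)>f_i/2$. Then $q^{f_i+1}\mid a^2$, and $q\geq5$ forces $a=0$. Hence $\lambda(\Frob_{\fq_i})^2=-q^{f_i}$ in $\F_p$. Thus $-q$ is a nonzero square modulo the odd prime $p$, and $p$ splits in $\Q(\sqrt{-q})$.
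\end{proof}

\end{document}
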